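# Uniform simultaneous approximation and the dimension of sets of very singular vectors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the totally irrational vectors in $\mathbf R^d$ whose uniform exponent of simultaneous rational approximation takes a given value $\mu$ in $(1/d,1)$. The Hausdorff dimension of this set was known only for $d=2$. We compute it for every $d\ge 10$ and every $\mu\ge 1/d+8/d^3$, and for arbitrary $d$ when $\mu$ exceeds an explicit bound, which is at most $\sqrt2/2$. We compute the packing dimension in all cases. Neither dimension is, in general, a continuous function of $\mu$.

## 1. Introduction and results

In all that follows, $d\ge2$ is an integer and $\|\cdot\|$ is the distance to $\mathbf Z^d$ in the supremum norm. We write $\mathbf R^d_*$ for the set of vectors $\xi$ such that $1,\xi_1,\dots,\xi_d$ are linearly independent over $\mathbf Q$. By Dirichlet's Theorem, the inequality $\|x\xi\|\le X^{-1/d}$ can be solved in an integer $1\le x\le X$, whatever the value of $X\ge1$. Two classical exponents measure how far this can be improved.

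**Definition 1.1.** *For $\xi$ in $\mathbf R^d_*$, let $\lambda(\xi)$ (resp., $\hat\lambda(\xi)$) be the supremum of the real numbers $w$ such that*
$$\|x\xi\|\le X^{-w},\qquad 1\le x\le X,$$
*has an integer solution for arbitrarily large $X$ (resp., for all large $X$).*

One always has $1/d\le\hat\lambda(\xi)\le1$, and $\xi$ is called very singular when $\hat\lambda(\xi)>1/d$. We study the Hausdorff dimension $\dim_H$ and the packing dimension $\dim_P$ of
$$S_d(\mu)=\{\xi\in\mathbf R^d_*:\hat\lambda(\xi)=\mu\},\qquad S_d^+(\mu)=\{\xi\in\mathbf R^d_*:\hat\lambda(\xi)\ge\mu\}.$$

The set of all singular vectors has Hausdorff dimension $d^2/(d+1)$, by Cheung [4] and Cheung and Chevallier [5]. Bugeaud, Cheung and Chevallier [2, Problem 2] asked for the Hausdorff dimensions of $S_d(\mu)$ and $S_d^+(\mu)$. Using a lower bound of Baker [1], they obtained the first exact value.

**Theorem BCC.** *If $\sqrt2/2\le\mu<1$, then $\dim_H S_2^+(\mu)=2(1-\mu)$.*

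Das, Fishman, Simmons and Urbański [6] completed the case $d=2$ by means of their variational principle. For $d\ge3$ they gave asymptotic estimates as $\mu$ tends to $1/d$ or to $1$, and lower bounds for the packing dimension. Schleischitz [10, Theorem 2.2] proved that
$$\dim_H S_d^+(\mu)\ge d\Bigl(\frac{1-\mu}{1+\mu}\Bigr)^2.\tag{1.1}$$
He lists the determination of both dimensions for $d\ge3$ as an open problem [10, Problem 1]; see also [7]. To our knowledge, the Hausdorff dimension was not known for any $d\ge3$ and any $\mu$ in $(1/d,1)$.

For $1/d<\mu<1$, put
$$D_d(\mu)=\begin{cases}\left(\dfrac{\sqrt{d+1}-\sqrt{\mu(d\mu-1)}}{1+\mu}\right)^2&\text{if }(d\mu-1)(1-\mu)\ge\mu^2,\\[3mm] \dfrac{1-\mu}{\mu}&\text{otherwise.}\end{cases}\tag{1.2}$$
Put also $\mu_d=\bigl(\sqrt{(d-1)^2+1}-d+2\bigr)/2$. Thus $\mu_2=\sqrt2/2$, $\mu_3=(\sqrt5-1)/2$, and $\mu_d$ decreases to $1/2$.

**Theorem 1.1.** *Let $\mu<1$. Assume either that $d\ge10$ and $\mu\ge 1/d+8/d^3$, or that $d\ge2$ and $\mu\ge\mu_d$. Then*
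$$\dim_H S_d(\mu)=\dim_H S_d^+(\mu)=\max\{2(1-\mu),\,D_d(\mu)\}.\tag{1.3}$$

For instance, $\dim_H S_{10}(1/2)=\frac49(13-2\sqrt{22})=1.608\ldots$ The order $d^{-3}$ in the hypothesis is optimal: we show in Section 6 that the theorem becomes false if $8$ is replaced by $1/4$. We do not determine the Hausdorff dimension in the ranges left out by Theorem 1.1.

Our strategy comes from Bugeaud and Liao [3], who treated approximation to one real number by fractions with denominator a power of $b$. They prescribe the ordinary exponent to be $\theta$ times the uniform one. This bounds by $\theta$ the ratio of consecutive logarithmic scales of good approximation, and each scale costs a fixed proportion of digits. They add up these costs, and only then optimize over $\theta$. Accordingly, for $\theta>1$ we set
$$S_d(\mu,\theta)=\{\xi\in S_d(\mu):\lambda(\xi)=\theta\mu\}$$
and
$$g(\mu,\theta)=d-\frac{(d\mu-1)\theta}{\theta-1},\qquad F(\mu,\theta)=\frac{g(\mu,\theta)}{1+\theta\mu}=\frac{d(\theta-1-\theta\mu)+\theta}{(1+\theta\mu)(\theta-1)}.$$
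By a theorem of Marnat and Moshchevitin [8], the set $S_d(\mu,\theta)$ is empty unless
$$1+\theta^{-1}+\dots+\theta^{1-d}\le1/\mu.\tag{1.4}$$

**Theorem 1.2.** *Let $1/d<\mu<1$ and let $\theta>1$ satisfy (1.4). Then*
$$\dim_H S_d(\mu,\theta)\ge F(\mu,\theta),$$
*with equality whenever $g(\mu,\theta)\ge\lfloor1/\mu\rfloor+1$.*

For fixed $\mu$ and $\theta>1/(1-\mu)$, equality therefore holds for all large $d$. As $d$ tends to infinity, $F(\mu,\theta)/d$ and $D_d(\mu)/d$ tend to
$$\frac{\theta-1-\theta\mu}{(1+\theta\mu)(\theta-1)}\qquad\text{and}\qquad\Bigl(\frac{1-\mu}{1+\mu}\Bigr)^2,$$
which are the two dimensions found in [3]. In particular, (1.1) is asymptotically sharp.

The number $D_d(\mu)$ is the maximum of $F(\mu,\theta)$ over $\theta\ge1/(1-\mu)$. There is, however, a phenomenon with no $b$-ary counterpart: for a long time, $\xi$ may behave like a generic point of a rational subspace of dimension at most $1/\mu$. This produces the term $2(1-\mu)$ in (1.3), and controlling it is the main step from Theorem 1.2 to Theorem 1.1.

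For the packing dimension no restriction is needed.

**Theorem 1.3.** *For every $d\ge2$ and every $\mu$ in $(1/d,1]$, we have*
$$\dim_P S_d(\mu)=\dim_P S_d^+(\mu)=\max\Bigl\{\Bigl\lfloor\frac1\mu\Bigr\rfloor,\ \frac{d^2(1-\mu)}{d-\mu}\Bigr\}.$$

The lower bound is essentially contained in [6, Section 3.2]; the new part is the upper bound. The packing dimension is computed in [6, Theorem 3.8] for matrices with at least two columns, and Theorem 1.3 settles the case left open there.

It is asked in [6, Section 5] whether these dimensions vary continuously with $\mu$, and a jump of the packing dimension at $1/(d-1)$ is suspected. Theorem 1.3 confirms this for all $d\ge3$, the jump being $1/(d^2-d-1)$. The Hausdorff dimension can jump as well, although rational hyperplanes have been excluded.

**Theorem 1.4.** *We have $\dim_H S_3(1/2)\ge16/13$, whereas $\dim_H S_3^+(\mu)\le6/5$ for every $\mu>1/2$.*

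Section 2 recalls the variational principle. Theorems 1.2, 1.1 and 1.3 are proved in Sections 3, 4 and 5, in this order. Section 6 contains the proof of Theorem 1.4 and the example showing that (1.3) fails near $1/d$. We write $x^+=\max\{x,0\}$.

## 2. Classical results on the parametric geometry of numbers

The following objects go back to Schmidt and Summerer [11] and to Roy [9]. We number their components in decreasing order.

**Definition 2.1.** *A system is a continuous map $P=(P_0,\dots,P_d)$ on a half-line $[t_0,\infty)$, piecewise linear with finitely many break points in each bounded interval, such that*
$$P_0\ge\dots\ge P_d\ge0,\qquad P_0(t)+\dots+P_d(t)=t,$$
*and the following two conditions hold.*

*(S1) On each interval of linearity, some consecutive components $P_i,\dots,P_j$ coincide and have slope $1/(j-i+1)$, and the others are constant. We say that $P_i,\dots,P_j$ move. We denote their common value by $h(t)$ and put $\delta(t)=j$.*

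*(S2) The function $h$ has no upward jump.*

*The system is proper if $P_d$ is unbounded.*

At a break point, the moving components, $h$ and $\delta$ are those of the interval on its right. We put
$$T=P_0,\qquad Q=P_1+\dots+P_d,\qquad G(t)=\int_{t_0}^t\delta(\tau)\,d\tau,$$
and
$$\hat\lambda(P)=\liminf_{t\to\infty}\frac TQ,\quad \lambda(P)=\limsup_{t\to\infty}\frac TQ,\quad \underline\delta(P)=\liminf_{t\to\infty}\frac{G(t)}t,\quad\overline\delta(P)=\limsup_{t\to\infty}\frac{G(t)}t.$$

**Theorem 2.2** ([6, Theorems 4.2 and 4.6]). *Let $B$ be a Borel subset of $[0,\infty]^2$. The Hausdorff (resp., packing) dimension of*
$$\{\xi\in\mathbf R^d_*:(\hat\lambda(\xi),\lambda(\xi))\in B\}$$
*is the supremum of $\underline\delta(P)$ (resp., of $\overline\delta(P)$) over the proper systems with $(\hat\lambda(P),\lambda(P))\in B$.*

Let us explain the translation from [6]. There, the logarithms of the successive minima of the lattice
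$$\{(e^{t/d}(x\xi+p),\,e^{-t}x):p\in\mathbf Z^d,\ x\in\mathbf Z\}$$
are approximated, up to a bounded error, by a $d\times1$ template $f_1\le\dots\le f_{d+1}$. These functions are piecewise linear, with slopes in $[-1,1/d]$ and constant sum. Wherever $f_j<f_{j+1}$, the sum $f_1+\dots+f_j$ is convex with slopes in $\{j/d,(j-1)/d-1\}$. For a Borel condition invariant under bounded perturbations, the two dimensions are the suprema of the lower and upper average contraction rates of the templates satisfying it.

Put $P_i=(t-df_{i+1})/(d+1)$. The conditions now say that the $P_i$ are non-decreasing, that their sum has slope $1$, and that $P_0+\dots+P_j$ is concave with slopes in $\{0,1\}$ wherever $P_j>P_{j+1}$. Up to additive constants and a translation of $t$, this is Definition 2.1. When $P_i,\dots,P_j$ move, the set $S_-$ of [6, Definition 4.5] is $\{j+1\}$, so the contraction rate is $j$.

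By the Dani correspondence (see [6, Section 3.1]), the lower and upper limits of $-f_1/t$ equal $(w-1/d)/(w+1)$ with $w=\hat\lambda(\xi)$ and $w=\lambda(\xi)$, respectively. Hence $\xi$ and $P$ have the same exponents. Finally, by Mahler's duality, $P_d$ is bounded if and only if the dual lattice has, for all $t$, a non-zero vector of length $O(e^{-t/d})$. This means that $\xi\notin\mathbf R^d_*$.

We record some elementary facts. Since $h$ has slope at most $1$ and no upward jump, for $t<t'$ we have
$$t'-t\ge h(t')-h(t),\quad\text{and $h$ takes on $(t,t')$ every value $z$ with $h(t)<z<h(t')$.}\tag{2.1}$$

A *pause* is a maximal interval $[a,b]$, with $a<b$, on which $T$ is constant. Pauses are bounded, because $T\ge t/(d+1)$. At the end of a pause $P_0$ starts to move, so (S2) gives
$$h(b)=P_1(b)=T(b).\tag{2.2}$$

The quotient $T/Q$ decreases during pauses and is non-decreasing elsewhere. Hence, if there are infinitely many pauses, $\lambda(P)$ can be computed along their left endpoints and $\hat\lambda(P)$ along their right endpoints. If, moreover, $\delta$ is non-increasing between any two consecutive left endpoints, we call $P$ *concave*. The function $G$ is then concave between these points, so $\underline\delta(P)$ can be computed along them.

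Our constructions use two operations. Both start with $h=P_d$, so (S2) allows them at any time.

* To *fill up to* $z<T$ is to raise the lowest components together, along with those they meet, until $P_d=z$. Meanwhile $\delta=d$.
* A *relay* raises $P_d$ alone to $P_{d-1}$, then $P_{d-1}$ alone to $P_{d-2}$, and so on, until $P_1$ reaches $P_0$. It turns the position $(x_0,x_1,\dots,x_d)$ into $(x_0,x_0,x_1,\dots,x_{d-1})$, after which $P_0$ may move.

During a relay, $\delta$ is non-increasing. If the relay ends at time $b$, then the integral of $d-\delta$ over it is
$$\sum_{i=1}^d(d-i)(x_{i-1}-x_i)=dT(b)-Q(b).\tag{2.3}$$

## 3. Proof of Theorem 1.2

### 3.1. Upper bound

The following setting is also used in Subsections 4.1 and 5.1. Let $1/d<\mu\le1$ and let $P$ be a proper system with $\hat\lambda(P)\ge\mu$. Put $k=\lfloor1/\mu\rfloor$, so that $1\le k\le d-1$. Choose $u$ with $1/\mu<u<k+1$ and put $v=d-u>0$. At the end of each argument, $u$ will tend to $1/\mu$.

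Discarding an initial segment of $P$ changes $G$ only by a constant. We may thus assume that $P_0$ moves at $t_0$ and that
$$Q(t)\le uT(t)\qquad(t\ge t_0).\tag{3.1}$$
If $P_0,\dots,P_j$ move, then $jT\le Q$, whence $j\le k$. In particular $P_d$ moves only during pauses, and there are infinitely many pauses. Let $M$ be the set of times which are not interior to a pause.

Our first lemma gives the cost of a pause. It takes the place of the count of prescribed digits in [3].

**Lemma 3.1.** *Let $[a,b]$ be a pause of length $r$, and write $T=T(b)$. Then*
$$G(b)-G(a)\le dr-\sum_{i=2}^d\min\{r,\,T-P_i(b)\}\le dr-v\min\{r,T\}.$$

*Proof.* Let $a\le t<b$. If $\delta(t)\ge i$, then $h(t)\le P_i(b)$, so $b-t\ge T-P_i(b)$ by (2.1) and (2.2). Thus $\delta<i$ on a subinterval of length $\min\{r,T-P_i(b)\}$. Since $d-\delta$ is the number of indices $i\le d$ with $\delta<i$, the first inequality follows.

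For the second, observe that $\min\{r,x\}\ge (x/T)\min\{r,T\}$ for $0\le x\le T$. Moreover, (2.2) and (3.1) give
$$\sum_{i=2}^d(T-P_i(b))=dT-Q(b)\ge vT.\qquad\square$$

We always have $G'\le(d+1)Q'$, so $\underline\delta(P)=0$ if $\lambda(P)$ is infinite. Suppose now that $\lambda(P)=\theta\mu$ is finite. Choose $\ell>\lambda(P)$ and put
$$\gamma=d-\frac{v\ell}{u\ell-1}.$$
As $(u,\ell)$ tends to $(1/\mu,\lambda(P))$, the number $\gamma$ tends to $g(\mu,\theta)$, with the convention $g(\mu,1)=-\infty$.

**Proposition 3.2.** *Let $\Gamma\ge\max\{\gamma,u\}$. Assume that, at every large time at which $P_0$ moves, the number of moving components is at most $\Gamma$. Then the restriction of $G-\Gamma Q$ to $M$ is eventually non-increasing, and*
$$\underline\delta(P)\le\frac{\Gamma}{1+\lambda(P)}.$$

*Proof.* When $P_0,\dots,P_j$ move at a large time, we have $G'=j=(j+1)Q'\le\Gamma Q'$.

For a late pause $[a,b]$ we have $T\le\ell Q(a)$, and therefore
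$$r=Q(b)-Q(a)\le(u-1/\ell)T.$$
Hence $\min\{r,T\}\ge r\min\{1,\ell/(u\ell-1)\}$, and Lemma 3.1 yields
$$G(b)-G(a)\le r\max\{u,\gamma\}\le\Gamma\,(Q(b)-Q(a)).$$
This proves the first assertion, so $G\le\Gamma Q+O(1)$ on $M$. We divide by $t=Q+T$ and let $t$ run through left endpoints of pauses along which $T/Q$ tends to $\lambda(P)$. $\square$

The choice $\Gamma=\max\{\gamma,k+1\}$ is always allowed. In the limit it gives
$$\underline\delta(P)\le\frac{\max\{g(\mu,\theta),\,k+1\}}{1+\theta\mu}.\tag{3.2}$$
By Theorem 2.2, this proves the upper bound in Theorem 1.2.

### 3.2. Lower bound

By (1.4) and $1/\mu<d$, there is $\beta$ in $[\theta^{1-d},1)$ such that the numbers
$$x_i=\max\{\theta^{1-i},\beta\},\qquad 1\le i\le d,$$
have sum $1/\mu$. Start from the position $x=(1,x_1,\dots,x_d)$. Move $P_0$ alone to $\theta$, fill up to $\theta\beta$, and perform a relay.

After the filling we have $P_i=\max\{\theta^{1-i},\theta\beta\}$ for $i\ge1$, so the relay ends at the position $\theta x$. Repeating this cycle at the scales $\theta,\theta^2,\dots$, we obtain a proper concave system $P$. The quotient $T/Q$ equals $\theta\mu$ at the beginning of each pause and $\mu$ at its end. Hence $\hat\lambda(P)=\mu$ and $\lambda(P)=\theta\mu$.

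During the first cycle, $Q$ increases by $(\theta-1)/\mu$. By (2.3), the function $G$ increases by
$$d\,\frac{\theta-1}\mu-\theta\Bigl(d-\frac1\mu\Bigr)=g(\mu,\theta)\,\frac{\theta-1}{\mu}.$$
Neither $G$ nor $Q$ changes while $P_0$ moves alone. Therefore $G=g(\mu,\theta)Q+O(1)$ at the left endpoints of the pauses, where $t=(1+\theta\mu)Q$. Thus $\underline\delta(P)=F(\mu,\theta)$, and Theorem 2.2 completes the proof. $\square$

## 4. Proof of Theorem 1.1

We begin with the optimization over $\theta$. Note that $g(\mu,\theta)\ge1/\mu$ if and only if $\theta\ge1/(1-\mu)$, and that every such $\theta$ satisfies (1.4).

**Lemma 4.1.** *For $1/d<\mu<1$, the maximum of $F(\mu,\theta)$ over $\theta\ge1/(1-\mu)$ is $D_d(\mu)$.*

*Proof.* Here we take $u=1/\mu$ and $v=d-u$. The variable $x=u(1-1/\theta)$ runs through $[1,u)$, and
$$d-F(\mu,\theta)=\frac u{u+1}\Bigl(\frac vx+\frac{d+1}{u+1-x}\Bigr).$$
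The right-hand side is convex on $(0,u+1)$ and minimal at
$$x_0=\frac{(u+1)\sqrt v}{\sqrt v+\sqrt{d+1}}=\sqrt{v(d+1)}-v<u.$$
The inequality $x_0\ge1$ is equivalent to $v(u-1)\ge1$, which is the condition in (1.2). When it holds, the maximum of $F$ is
$$d-\frac{u}{(\sqrt{d+1}-\sqrt v)^2}=\Bigl(\frac{u\sqrt{d+1}-\sqrt v}{u+1}\Bigr)^2.\tag{4.1}$$
Otherwise the maximum is attained at $x=1$ and equals $u-1$. $\square$

### 4.1. Upper bound

We return to the setting of Subsection 3.1. We need a second way of computing $G$, by integration over the values of the components. Put $z_0=T(t_0)$. For $0<z<T(t)$, let $n(t,z)$ be the number of indices $i\ge1$ with $P_i(t)>z$. Then
$$\int_0^{T(t)}n(t,z)\,dz=Q(t).\tag{4.2}$$

**Lemma 4.2.** *We have*
$$G(t)=\int_{z_0}^{T(t)}c(t,z)\,dz+O(1),$$
*where, for almost every $z$ and with $n=n(t,z)$, the integrand satisfies $c(t,z)\le n(n+1)$. Moreover, $c(t,z)\le n^2$ unless $P_0,\dots,P_n$ all pass through $z$ at the same time. In particular, $c(t,z)\le n^2$ if $n>k$.*

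*Proof.* Let $z>z_0$ differ from the values of the components at $t$ and at the break points. Each $P_i$ takes the value $z$ at a single time $\tau_i(z)$. Since $\sum_i P_i'=1$, we have $G(t)=\sum_i\int_{t_0}^t\delta\,P_i'$. A change of variable gives the stated formula with
$$c(t,z)=\sum_{i=0}^n\delta(\tau_i(z)),$$
the values $z\le z_0$ contributing at most $d(d+1)z_0$.

Now $\delta(\tau_i(z))$ is the largest $j$ with $\tau_j(z)=\tau_i(z)$. Hence
$$c(t,z)=\frac{n(n+1)}2+\#\{(i,j):0\le i<j\le n,\ \tau_i(z)=\tau_j(z)\}.$$
There are $n(n+1)/2$ pairs $i<j$. If the times are not all equal, at least $n$ of these pairs are not counted. The last assertion holds because at most $k$ other components move together with $P_0$. $\square$

The next statement deals with the systems for which (3.2) is not sufficient.

**Proposition 4.3.** *Let $1/d<\mu<1$, and let $P$ be a proper system with $\hat\lambda(P)\ge\mu$ and $\underline\delta(P)>D_d(\mu)$. Then:*

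*(a) $\underline\delta(P)\le(k+1)\,d(1-\mu)/(d-\mu)$;*

*(b) $\underline\delta(P)\le(\mu^{-2}+d-\mu^{-1})/(\mu^{-1}+1)$;*

*(c) if $\mu\ge\mu_d$, then $\underline\delta(P)\le2(1-\mu)$.*

*Proof.* Since $\underline\delta(P)>0$, the exponent $\lambda(P)=\theta\mu$ is finite. If we had $g(\mu,\theta)\ge k+1$, then (3.2) and Lemma 4.1 would give $\underline\delta(P)\le F(\mu,\theta)\le D_d(\mu)$. Thus
$$g(\mu,\theta)<k+1\qquad\text{and}\qquad\underline\delta(P)\le\frac{k+1}{1+\lambda(P)}.\tag{4.3}$$

(a) There are infinitely many pauses $[a,b]$ in which $P_d$ moves. When it first moves in such a pause, we have $h=P_d(a)$. So $b-a\ge T(a)-P_d(a)$ by (2.1) and (2.2), and (3.1) gives
$$Q(a)\le(u-1)T(a)+P_d(a).\tag{4.4}$$
As $P_d\le Q/d$, we obtain $\lambda(P)\ge(d-1)/(d(u-1))$. In the limit,
$$1+\lambda(P)\ge\frac{d-\mu}{d(1-\mu)},$$
which is a weak form of the inequality of [8]. Together with (4.3), this proves (a).

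(b) Suppose first that, from some time on, $P_0,\dots,P_k$ never all move together. Then Proposition 3.2 applies with $\Gamma=\max\{\gamma,u\}$, and in the limit
$$\underline\delta(P)\le\frac{\max\{g(\mu,\theta),1/\mu\}}{1+\theta\mu}.$$
Lemma 4.1 forces $g(\mu,\theta)<1/\mu$. As $\theta\ge1$, we get $\underline\delta(P)\le\mu^{-2}/(\mu^{-1}+1)$, which suffices.

In the opposite case, take a large time $\tau$ at which $P_{k+1}$ moves. Let $b$ be the first later time at which $P_0,\dots,P_k$ move together. Then $n=n(b,z)\ge k$ for all $z<T(b)$.

We claim that $c(b,z)\le n^2$ for almost all $z$ in $(z_0,T(b))$. By Lemma 4.2, only the case $n=k$ needs an argument, and there we may assume that
$$h(\tau)\le P_{k+1}(b)<z<T(b)=h(b).$$
By (2.1), some component passes through $z$ during $(\tau,b)$, and it must be one of $P_0,\dots,P_k$. By the choice of $b$, these do not all move at that time. The claim follows from Lemma 4.2.

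For $k\le n\le d$ we have $n^2\le(d+k)n-dk$. With (4.2), this gives
$$G(b)\le(d+k)Q(b)-dk\,T(b)+O(1).$$
The function $x\mapsto((d+k)x-dk)/(x+1)$ is increasing, and $Q(b)/T(b)\le u$. Since $b$ is arbitrarily large,
$$\underline\delta(P)\le\frac{(d+k)u-dk}{u+1}=\frac{u^2+(u-k)v}{u+1}\le\frac{u^2+v}{u+1}.$$
Letting $u$ tend to $1/\mu$ proves (b).

(c) Here $k=1$. Put $y=u-1$, so that $0<y<1$, and suppose that $\underline\delta(P)>2(1-\mu)$. In view of (4.3), for $(u,\ell)$ close enough to $(1/\mu,\lambda(P))$ we have $\gamma<2$ and $\underline\delta(P)>2y/u$.

By Proposition 3.2, the function $H=G-2Q$ is eventually non-increasing on $M$, hence bounded above on $M$. For large $t$ in $M$ we deduce that $Q(t)>yt/u$, that is, $Q(t)>yT(t)$. By (3.1), every late pause thus has length $r<T$.

Call a pause *deep* if one of $P_2,\dots,P_d$ moves in it. For a late deep pause $[a,b]$, we get from (2.1), (2.2) and (3.1) that
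$$\sum_{i=2}^dP_i(b)\le yT,\qquad r\ge T-P_2(b)\ge(1-y)T.\tag{4.5}$$
Since $T-r>0$, the first inequality of Lemma 3.1 gives
$$G(b)-G(a)\le r+\sum_{i=2}^d\bigl(P_i(b)-(T-r)\bigr)^+\le r+\bigl(yT-(T-r)\bigr)^+=2r-(1-y)T.$$
Consequently,
$$H(b)\le H(a)-(1-y)T\le-(1-y)T+O(1).\tag{4.6}$$

Now let $[a,b]$ be a late pause in which $P_d$ moves. Let $b'$ be the end of the preceding deep pause, and put $T'=T(b')$. Applying (4.5) and (4.6) to that pause, we find
$$P_d(a)=P_d(b')\le\frac{yT'}{d-1},\qquad H(a)\le H(b')\le-(1-y)T'+O(1).$$
Combined with (4.4), this yields
$$G(a)-\frac{2y}u\,a=H(a)+\frac2u\bigl(Q(a)-yT(a)\bigr)\le\Bigl(\frac{2y}{(d-1)u}-(1-y)\Bigr)T'+O(1).$$
We have $T'\le a$, and $a$ is arbitrarily large. Letting $u$ tend to $1/\mu$, we conclude that
$$\underline\delta(P)\le2(1-\mu)+\Bigl(\frac{2(1-\mu)}{d-1}-\frac{2\mu-1}\mu\Bigr)^+.$$
The expression in brackets decreases with $\mu$ and vanishes at $\mu_d$. This contradicts our supposition and proves (c). $\square$

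By Theorem 2.2 and (c), the upper bound in (1.3) holds for $\mu\ge\mu_d$. Now let $d\ge10$, so that $\mu_d<3/5$. It suffices to show that, for $1/d+8/d^3\le\mu\le3/5$, one of the bounds (a) and (b) is at most $D_d(\mu)$. Indeed, no system can then satisfy the hypotheses of Proposition 4.3.

Assume first that $1/4<\mu\le3/5$. Lemma 4.1 gives
$$D_d(\mu)\ge F\Bigl(\mu,\frac3{2(1-\mu)}\Bigr)=\frac{2(1-\mu)(d(1-\mu)+3)}{(2+\mu)(1+2\mu)}.$$
This is at least the bound (a) provided that
$$2\bigl(d(1-\mu)+3\bigr)(1-\mu/d)\ge(k+1)(2+\mu)(1+2\mu).$$
The left-hand side increases with $d$ and decreases with $\mu$. For fixed $k$, the right-hand side increases with $\mu$. So we only need to check $d=10$ and $(k,\mu)=(1,3/5),(2,1/2),(3,1/3)$, where the inequality reads
$$13.16\ge11.44,\qquad 15.2\ge15,\qquad 841/45\ge140/9.$$

Assume next that $\mu\le1/4$, and write now $u=1/\mu$ and $v=d-u$. Then
$$D_d(\mu)\ge F\Bigl(\mu,\frac1{1-2\mu}\Bigr)=\frac{(u+v/2)(u-2)}{u-1}.$$
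This is at least the bound (b), namely $(u^2+v)/(u+1)$, if and only if $v(u-3)\ge4$. For $4\le u\le d-1$, concavity gives $v(u-3)\ge d-4>4$. For $u>d-1$, we have $v=du(\mu-1/d)\ge8u/d^2$, whence
$$v(u-3)\ge\frac{8(d-1)(d-4)}{d^2}>4.$$
This proves the upper bound for $\dim_H S_d^+(\mu)$.

### 4.2. Lower bound

Theorem 1.2 and Lemma 4.1 give $\dim_H S_d(\mu)\ge D_d(\mu)\ge(1-\mu)/\mu$. It remains to obtain the lower bound $2(1-\mu)$ for $\mu>1/2$.

Take a rapidly increasing sequence $(L_n)$ of large numbers, with $L_{n+1}/L_n$ tending to infinity, and start from $(1,\dots,1)$. At the $n$-th stage, move $P_0,P_1$ together to $L_n$, move $P_0$ alone to $\mu L_n/(1-\mu)$, and perform a relay. The resulting system is concave. It is proper, since each relay shifts the components by one place.

At the end of the $n$-th pause we have $Q=T+L_n+o(L_n)$, so $\hat\lambda(P)=\mu$. At its beginning we have
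$$G=2L_n+o(L_n),\qquad t=\frac{L_n}{1-\mu}+o(L_n).$$
Hence $\underline\delta(P)=2(1-\mu)$, and Theorem 1.1 follows from Theorem 2.2. $\square$

## 5. Proof of Theorem 1.3

### 5.1. Upper bound

In the setting of Subsection 3.1, with no assumption on $\lambda(P)$, put
$$s=\max\Bigl\{k,\ \frac{d^2(u-1)}{du-1}\Bigr\},\qquad\alpha=\frac s{u-1}.$$
We show that $G(t)\le st+O(1)$. The function $G(t)-st$ is non-increasing wherever $\delta\le k$, so it is enough to consider a time $t$ with $\delta(t)>k$. Such a time lies in a pause $[a,b]$, with $t<b$.

Write $T=T(t)$, $n=n(t,z)$ and $n'=n(b,z)\ge n$. We claim that, for almost every $z$ in $(z_0,T)$,
$$c(t,z)\le sn+\alpha(n'-1).\tag{5.1}$$

If $n>k$, then $c(t,z)\le n^2$ by Lemma 4.2, while the right-hand side of (5.1) is at least $\alpha(un-1)$. By the choice of $s$, the inequality $n^2\le\alpha(un-1)$ holds for $n=1$ and for $n=d$. By convexity it holds for $1\le n\le d$.

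If $n\le k$, then $z\ge h(t)$, because $\delta(t)>k$. For $z>h(t)$, it follows from (2.1) and (2.2) that a further component passes through $z$ before the pause ends. Hence $n'\ge n+1$, and the right-hand side of (5.1) is at least $(s+\alpha)n$. As $u<k+1$, we have
$$s+\alpha\ge\frac{ku}{u-1}\ge k+1\ge n+1.$$
So (5.1) follows from $c(t,z)\le n(n+1)$.

Integrating (5.1) and using (4.2) and (3.1), we obtain, uniformly in $t$,
$$G(t)\le sQ(t)+\alpha\bigl(Q(b)-T\bigr)+O(1)\le sQ(t)+sT+O(1)=st+O(1).$$
Thus $\overline\delta(P)\le s$. We let $u$ tend to $1/\mu$ and apply Theorem 2.2.

### 5.2. Lower bound

We include a short construction; compare [6, Section 3.2]. Let $j$ be $1$ or $k$, and put $\beta=(1/\mu-j)/(d-j)$, which lies in $[0,1)$. Start from $(L,\dots,L)$ with $L\ge2$ and perform the following cycle:

1. move $P_0$ alone to $L^2$;
2. fill up to $\max\{L,\beta L^2\}$;
3. move $P_1,\dots,P_j$ together to $L^2$;
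4. move $P_0,\dots,P_j$ together to $L^3$.

Repeat it with $L^3$ in place of $L$, and so on. This defines a proper system. At the ends of the pauses, $Q/T$ tends to $j+(d-j)\beta=1/\mu$, so $\hat\lambda(P)=\mu$.

For $j=k$, the quotient $G/t$ tends to $k$ at the ends of the cycles. For $j=1$, at the ends of the fillings it tends to
$$\frac{d^2\beta}{1+d\beta}=\frac{d^2(1-\mu)}{d-\mu}.$$
Theorem 2.2 gives the required lower bound. $\square$

## 6. Small dimensions and small exponents

The two constructions below show that (1.3) does not hold for all $d$ and $\mu$.

*Proof of Theorem 1.4.* Let $d=3$ and $1/2<\mu<1$. Then $k=1$ and $D_3(\mu)=(1-\mu)/\mu<1$. Proposition 4.3 (a) and Theorem 2.2 give
$$\dim_H S_3^+(\mu)\le\max\Bigl\{1,\frac{6(1-\mu)}{3-\mu}\Bigr\}\le\frac65.$$
The bound for $\mu\ge1$ follows by inclusion.

For $\mu=1/2$ we build a system in stages. The $m$-th stage begins at the end of a long joint move of $P_0,P_1,P_2$, at a position $(L,L,L,o(L))$ with $L=L_m$ and $G=6L+o(L)$. We measure all quantities in units of $L$.

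Move $P_0$ alone to $2$, where $G/t=3/2+o(1)$, and perform a relay. We reach $(2,2,1,1)$, with $t=6$ and $G=10+o(1)$. Then repeat $m$ times the following block, which leads from $(z,z,z-1,1)$ to $(z+4,z+4,z+3,1)$:

1. move $P_0,P_1$ together to $z+3$;
2. move $P_0$ alone to $z+4$;
3. move $P_2$ alone to $z+3$;
4. move $P_1$ alone to $z+4$.

A block increases $t$ by $12$ and $G$ by $15$. In the last block, modify the fourth step by moving $P_1$ and $P_2$ together. Finally, move $P_0,P_1,P_2$ together to the next unit $L_{m+1}$, chosen so that $mL_m=o(L_{m+1})$.

This system is proper and concave. We have $Q=2T$ at the end of each pause of the stage except the last, where $Q/T=2+1/(4m+2)$. So $\hat\lambda(P)=1/2$. At the beginning of the pause in the $(i+1)$-th block,
$$\frac Gt=\frac{16+15i+o(1)}{13+12i}\ge\frac{16}{13}+o(1).$$
Hence $\underline\delta(P)=16/13$, and we conclude by Theorem 2.2. $\square$

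**Proposition 6.1.** *Let $d\ge3$, $v=1/(4d-3)$ and $\mu=1/(d-v)$, so that $\mu>1/d+1/(4d^3)$. Then $\dim_H S_d(\mu)\ge d-1$, whereas $2(1-\mu)$ and both expressions in (1.2) are smaller than $d-1$.*

*Proof.* Start from $(1,\dots,1,1-v)$. Move $P_0,\dots,P_{d-1}$ together to $2(1-v)$, then $P_0$ alone to $2$, then $P_d$ alone to $2(1-v)$, and then $P_1,\dots,P_{d-1}$ together to $2$. The position has been doubled, and iteration gives a proper system with $\hat\lambda(P)=\mu$.

Consider the cycle at scale $2^n$. The function $G(t)-(d-1)t$ is constant during the first and fourth steps. It decreases by $2^{n+1}v(d-1)$ during the second, and increases by $2^n(1-v)=2^{n+2}v(d-1)$ during the third. The earlier cycles have increased it by $(2^{n+1}-2)v(d-1)$ in total. It is therefore bounded below, so $\underline\delta(P)\ge d-1$, and Theorem 2.2 applies.

Clearly $2(1-\mu)$ and $(1-\mu)/\mu$ are smaller than $d-1$. By the identity (4.1), the first expression in (1.2) is smaller than $d-1$ if and only if $d-v>(\sqrt{d+1}-\sqrt v)^2$, that is, $4dv>1+4v^2$. This holds because $4dv=1+3v$ and $v<3/4$. $\square$
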